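\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\begin{center}
{\Large\bf Explicit asymptotically good quasi-cyclic codes\\[2mm] of constant index}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.} Over every finite field we construct, in deterministic polynomial time, asymptotically good quasi-cyclic codes whose index does not grow with the length. More precisely, for $n$ a power of a fixed prime other than the characteristic, we find circulant $n\times n$ matrices $A,B$ such that $(I\,|\,A\,|\,B)$ generates a code of minimum distance $\Omega(n)$. The same is done at every rate $k/(k+2)$. This gives three explicit vectors whose cyclic shifts form an expanding generating set of $\F_2^n$, and an explicit good member of the Wozencraft ensemble of rate $1/3$. We also obtain good codes of every index $\ell\geqslant2$ and every rate below $1-1/\ell$, which for $\ell=2$ are dihedral group codes. The outer codes in our concatenations come from elliptic curves and from one-dimensional non-split tori.

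\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

A linear code of length $N=\ell n$ is {\it quasi-cyclic} of {\it index} $\ell$ and {\it circulant size} $n$ if it is preserved by the simultaneous cyclic shift of $\ell$ blocks of $n$ coordinates. It is not known whether cyclic codes ($\ell=1$) are asymptotically good. In contrast, counting shows that good codes exist already for $\ell=2$ \cite{CPW,Kasami}. The same holds for {\it dihedral group codes} \cite{BM} and {\it additive cyclic codes} \cite{SWS}; see the survey \cite{FL}. In the language of graphs, the cyclic shifts of a bounded number of random vectors form an expanding generating set of $\F_2^n$ for suitable $n$. This fact underlies the Cayley expanders of Alon, Lubotzky and Wigderson \cite{ALW}, \cite[\S 11]{HLW}.

None of these arguments says how to find the codes. We consider the problem of doing so {\it explicitly}, i.e., of computing a generator matrix deterministically in time $N^{O(1)}$. To our knowledge, all earlier explicit constructions give up either the constant index or the linear distance. Justesen codes \cite{Justesen} and the LDPC codes of \cite{JMOPT} are good, but their index is at least of order $\log N$. BCH codes of constant rate have distance of order $N/\log N$. Berlekamp and Justesen \cite{BJ} reach $N/\sqrt{\log N}$ with cyclic codes, assuming a form of Artin's conjecture. Guruswami and Li \cite{GL}, who raise the problem of finding a good code in the closely related {\it Wozencraft ensemble}, obtain distance $\Omega(\sqrt N)$ at rate $1/2$.

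We achieve constant index and linear distance together, unconditionally and over any $\F_q$. Theorem~\ref{systematic} gives systematic codes of index $k+2$ and rate $k/(k+2)$. Theorem~\ref{bias} brings the relative distance arbitrarily close to $1-1/q$. Theorem~\ref{torus} treats every index $\ell\geqslant2$ and the dihedral groups. Binary parameters are collected in Table~\ref{binary}. Index $2$ at rate exactly $1/2$ and prime circulant sizes are not covered (Remark~\ref{open}).

The idea that concatenation can retain cyclic symmetry is due to Berlekamp and Justesen \cite{BJ} (also see \cite{Jensen}), and exhaustive search for a short inner code goes back to \cite{Forney}. When the circulant size is prescribed, however, the outer code must be stable under a constacyclic shift of given length and given constant, over a field that usually lacks the corresponding roots of unity. We therefore replace these roots by a torsion point of an elliptic curve, as Couveignes and Lercier \cite{CL} do for normal bases. The constant is then adjusted by means of the Tate pairing (cf.\ \cite{FR}).

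\tableofcontents

\section{Elliptic curves and constacyclic shifts}

Let $K$ be a finite field of order $Q$ and characteristic $p$. We freely use the Riemann--Roch theorem, the Hasse bound, and the fact that a divisor of degree $0$ on an elliptic curve is principal exactly when its points sum to the neutral element $O$. Two further results are needed.

\begin{theorem}[{\cite{Ruck}}]\label{ruck}
If $a\in\Z$, $|a|\leqslant2\sqrt Q$ and $p\nmid a$, then there is an elliptic curve $E/K$ such that $E(K)$ is cyclic of order $Q+1-a$.
\end{theorem}

\begin{theorem}[Weil reciprocity {\cite[Exercise 2.11]{Silverman}}]\label{weil}
If the divisors of nonzero functions $u,\psi\in K(E)$ have disjoint supports, then $u(\dv\psi)=\psi(\dv u)$.
\end{theorem}

Throughout this section we fix $\lambda\in K^*$ and integers $1\leqslant k<h$, $t\geqslant1$ such that
\begin{equation}\label{size}
p\nmid t,\qquad \sqrt Q\geqslant(h+2)t .
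\end{equation}
Every curve of genus $1$ over $K$ then has at least $(\sqrt Q-1)^2\geqslant(h+1)^2t^2\geqslant 9t^2$ rational points.

\subsection{A twisted translation}

Put $t'=t$ for odd $t$ and $t'=2t$ for even $t$, so that $p\nmid t'$. The Hasse interval contains two consecutive multiples $Q+1-a$ of $t'$. Their values of $a$ differ by $t'$, hence one of them is prime to $p$. By Theorem~\ref{ruck} there is a curve $E/K$ with a rational point $P'$ of order $t'$. The point $P:=2P'$ has order $t$. Let
$$
\tau(X):=X+P,\qquad Z:=\sum_{j=0}^{t-1}(jP).
$$

\begin{lemma}\label{twist}
There are points $B,B'\in E(K)\setminus\langle P'\rangle$ and a function $u\in K(E)$ such that
$$
\dv u=(B-P)-(B'-P)-(B)+(B'),\qquad \prod_{j=0}^{t-1}u\circ\tau^j=\lambda .
$$
\end{lemma}

\begin{proof}
For any rational $B,B'\notin\langle P'\rangle$ the displayed divisor is principal. Take a function $u\in K(E)$ with this divisor. The divisor of $\prod_j u\circ\tau^j$ telescopes to zero, so the product is a constant $\kappa\in K^*$. Evaluation at $O$ gives $\kappa=u(Z)$.

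Put $X_0:=(t-1)P'$. Since $\sum_j jP=tX_0$, there is $\psi\in K(E)$ with $\dv\psi=Z-t(X_0)$. The function $\varphi(X):=\psi(X-P)/\psi(X)$ satisfies
$$
\dv\varphi=t(X_0)-t(X_0+P).
$$
The support of $\dv\psi$ lies in $\langle P'\rangle$ and that of $\dv u$ lies outside it. Theorem~\ref{weil} yields
\begin{equation}\label{kappa}
\kappa=u(X_0)^t\,\varphi(B)/\varphi(B').
\end{equation}

Now fix $B'$ and consider the smooth projective cover of $E$ given by
$$
z^t=\frac{\varphi}{\lambda\,\varphi(B')} .
$$
It is unramified, because $p\nmid t$ and $t$ divides $\dv\varphi$. It is geometrically irreducible, because the class of $(X_0)-(X_0+P)$ has order exactly $t$. Thus it has genus $1$ and at least $9t^2$ rational points. At most $2t^2$ of them lie over $\langle P'\rangle$. Take any other one, and let $B$ be its image in $E$ and $z_0\in K^*$ its value of $z$. Then \eqref{kappa} reads $\kappa=\lambda\,(z_0u(X_0))^t$. It remains to divide $u$ by $z_0u(X_0)$.
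\end{proof}

With these data put
$$
D:=kZ+(B)-(B'),\qquad Tf:=u\cdot(f\circ\tau).
$$
We have $\deg D=kt$ and $\dv u=\tau^*D-D$, which proves

\begin{corollary}\label{operator}
The operator $T$ preserves the $kt$-dimensional space $\LL(D)$, and $T^t=\lambda$.
\end{corollary}

\subsection{The outer code}

Let $\Lambda:=K[x]/(x^t-\lambda)$. The weight of an element of $\Lambda$ is taken in the basis $1,x,\dots,x^{t-1}$, and that of a tuple is the sum of the weights of its entries.

\begin{theorem}\label{outer}
Under \eqref{size} one can compute in time $Q^{O(1)}$ a $k\times(h-k)$ matrix $A$ over $\Lambda$ such that
$$
\wt(c,cA)\geqslant(h-k)t\qquad\text{for all nonzero }c\in\Lambda^k .
$$
\end{theorem}

\begin{proof}
Choose $S_1,\dots,S_h\in E(K)$ in distinct cosets of $\langle P\rangle$, other than those of $O,B,B'$, so that
\begin{equation}\label{nonprincipal}
t(S_1+\dots+S_k)\neq B-B' .
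\end{equation}
If $S_1$ is chosen last, each step excludes at most $(h+2)t+t^2<(h+1)^2t^2$ points, so the choice is possible. For $f\in\LL(D)$ define
$$
c_i(f):=\sum_{j=0}^{t-1}(T^jf)(S_i)\,x^{t-1-j}\in\Lambda\qquad(1\leqslant i\leqslant h).
$$
Corollary~\ref{operator} gives $c_i(Tf)=x\,c_i(f)$. Hence the words $(c_1(f),\dots,c_h(f))$ form a $\Lambda$-submodule of $\Lambda^h$. Moreover,
$$
(T^jf)(S_i)=u(S_i)\,u(S_i+P)\cdots u\big(S_i+(j-1)P\big)\cdot f(S_i+jP),
$$
and all these values of $u$ are finite and nonzero. So the zero coefficients of the word correspond to the zeros of $f$ among the $ht$ points $S_i+jP$. A nonzero $f$ has at most $\deg D=kt$ such zeros, whence the weight is at least $(h-k)t$.

If $c_1(f)=\dots=c_k(f)=0$, then $f\in\LL\big(D-\sum_{i\leqslant k}\sum_j(S_i+jP)\big)$. This divisor has degree $0$ and is not principal by \eqref{nonprincipal}, so $f=0$. Comparing dimensions, we see that the submodule projects bijectively onto its first $k$ entries. It is therefore the graph of a $\Lambda$-linear map, whose matrix is $A$.

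The curve and all the points are found by running through the Weierstrass equations over $K$ and their rational points. The functions $u,\psi$, a basis of $\LL(D)$ and the matrix $A$ are then obtained by linear algebra of size polynomial in $ht\leqslant\sqrt Q$.
\end{proof}

\section{Quasi-cyclic codes}

Let $\F_q$ have characteristic $p$ and put $R_n:=\F_q[x]/(x^n-1)$, where always $p\nmid n$. Quasi-cyclic codes of index $\ell$ and circulant size $n$ are the $R_n$-submodules of $R_n^\ell$. We write $\bar c(x):=c(x^{-1})$, and $\Phi_n$ for the cyclotomic polynomial.

Fix a prime $r\neq p$. For $r\mid n$ let $I_n\subset R_n$ be the ideal generated by $x^{n/r}-1$. It has dimension $(1-1/r)n$ and, since $R_n$ is semisimple, it is a ring with its own identity. For a power $m>1$ of $r$ we have
$$
I_m\simeq\F_q[y]/(\Phi_m(y))\simeq\prod_\nu K_\nu,\qquad K_\nu\simeq\F_{q^e},
$$
where $e$ is the order of $q$ modulo $m$. Let $\lambda_\nu\in K_\nu$ be the image of $y$; it has order $m$.

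Denote by $c_0$ the largest power of $r$ dividing $q^{2(r-1)}-1$. By lifting the exponent, the largest power of $r$ dividing $q^{2(r-1)e}-1$ is at most $c_0e$. Hence
\begin{equation}\label{order}
m/c_0\leqslant e\leqslant m .
\end{equation}

If $n=mt$, the substitution $y=x^t$ embeds $R_m$ in $R_n$ and gives
\begin{equation}\label{decomp}
I_n=\bigoplus_{j=0}^{t-1}x^jI_m\ \simeq\ \prod_\nu K_\nu[x]/(x^t-\lambda_\nu).
\end{equation}
Thus a word $w\in I_n^h$ is uniquely written as $\sum_{j<t}x^jw_j$ with $w_j\in I_m^h$. We call the $w_j$ its {\it blocks}. They occupy disjoint sets of positions, so $\wt w=\sum_j\wt w_j$. A matrix with entries in $I_m$ acts on each block separately.

The inner codes are supplied by the next two lemmas. The first is the counting argument of \cite{CPW,Kasami,BM}. As usual, $H_q$ is the $q$-ary entropy function. From now on, implied constants may depend on all parameters other than the lengths.

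\begin{lemma}\label{inner}
Let $\ell\geqslant2$, $0<\gamma\leqslant1-1/q$, and let $U_\nu\subset K_\nu$ be sets of size at least $q^{\ell mH_q(\gamma)}$. In time $q^{O(m)}$ one can find $\beta_1,\dots,\beta_{\ell-1}\in\prod_\nu U_\nu\subset I_m$ such that
$$
\wt\Big(v,\ \sum_i\beta_iv_i\Big)>\gamma\ell m\qquad\text{for all nonzero }v\in I_m^{\ell-1}.
$$
\end{lemma}

\begin{proof}
There are fewer than $q^{\ell mH_q(\gamma)}$ words $(v,v')\in I_m^{\ell-1}\times I_m$ with $v\ne0$ and weight at most $\gamma\ell m$. For each of them some $v_i$ has a nonzero component in some $K_\nu$. Once the other $\beta_{i'}$ are fixed, the equation $\sum_i\beta_iv_i=v'$ determines that component of $\beta_i$. For uniformly random $\beta_1,\dots,\beta_{\ell-1}$ the equation thus holds with probability at most $1/|U_\nu|$. By the union bound a suitable tuple exists, and we find it by testing all tuples against all $v$.
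\end{proof}

By a {\it common zero} of a word in $R_n^M$ we mean a position in $\Z/n$ at which all $M$ entries have coefficient zero.

\begin{lemma}\label{inner2}
Let $h\geqslant1$, $\eta>0$ and $M:=\lceil2c_0(h+1)/\eta\rceil$. In time $q^{O(m)}$ one can find an $h\times M$ matrix $\Gamma$ over $I_m$ such that $v\Gamma$ has at most $\eta m/2$ common zeros for every nonzero $v\in I_m^h$.
\end{lemma}

\begin{proof}
Fix $v\neq0$ and $Y\subset\Z/m$ with $|Y|>\eta m/2$. For random $\Gamma$ the entries of $v\Gamma$ are independent and uniform in the ideal generated by the $v_i$. This is a cyclic code of dimension at least $e$, so any $e$ cyclically consecutive coordinates are linearly independent on it. By averaging, some $e$ consecutive positions include more than $\eta e/2$ elements of $Y$. Therefore $v\Gamma$ vanishes on $Y$ with probability at most $q^{-M\eta e/2}\leqslant q^{-(h+1)m}$, by \eqref{order}. There are fewer than $q^{(h+1)m}$ pairs $(v,Y)$, and we conclude as before.
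\end{proof}

\section{Codes associated with elliptic curves and tori}

\subsection{Codes from elliptic curves}

Fix $1\leqslant k<h$ with $k=1$ or $h=k+1$. Let $m(n)$ be the least power of $r$ that is at least $\max\{r,\ 2c_0\log_q((h+2)n)\}$. We call an integer $n>1$ prime to $p$ {\it admissible} if it is a multiple of $m(n)$ or a power of $r$. For such $n$ put
$$
m:=\min\{n,m(n)\}=O(\log n),\qquad t:=n/m .
$$
In particular, the searches of Lemmas~\ref{inner} and~\ref{inner2} take time $n^{O(1)}$.

\begin{lemma}\label{blocks}
For admissible $n$ one can compute in time $n^{O(1)}$ a $k\times(h-k)$ matrix $A_0$ over $I_n$ such that $(c,cA_0)$ has at least $(1-k/h)t$ nonzero blocks for every nonzero $c\in I_n^k$.
\end{lemma}

\begin{proof}
For $t=1$ any matrix will do. Otherwise $m=m(n)$, and \eqref{order} shows that $Q=q^e$ satisfies \eqref{size} and $Q=n^{O(1)}$. Apply Theorem~\ref{outer} in each factor of \eqref{decomp}, and let $A_0$ have the resulting matrices as its components. A nonzero $c$ is nonzero in some factor. There the word has at least $(h-k)t$ nonzero coefficients, and each block accounts for at most $h$ of them.
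\end{proof}

Until Theorem~\ref{bias} we take $h=k+1$. Fix $0<\gamma\leqslant1-1/q$ such that $(k+2)H_q(\gamma)\leqslant e/m$ for all powers $m>1$ of $r$, as \eqref{order} permits, and put
$$
\delta:=\frac{\gamma(k+2)}{2(k+1)}<1 .
$$

\begin{theorem}\label{admissible}
For admissible $n$ one can compute in time $n^{O(1)}$ a $k\times2$ matrix $A_n$ over $I_n$ such that
$$
\{(c,cA_n)\mid c\in I_n^k\}
$$
is a quasi-cyclic code of index $k+2$, dimension $(1-1/r)kn$ and distance greater than $2\delta n$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{inner} with $\ell=k+2$ and $U_\nu=K_\nu$. To the word $w=(c,cA_0)\in I_n^{k+1}$ append the entry $\sum_i\beta_iw^{(i)}$, where $w^{(i)}$ are the entries of $w$. This defines $A_n$. For $c\neq0$ at least $t/(k+1)$ blocks of $w$ are nonzero. After the extension each of them has weight greater than $\gamma(k+2)m$.
\end{proof}

\begin{corollary}\label{lift}
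Let $n>1$ be a power of $r$. Suppose that $w\in R_n^{k+2}$ and $c\in R_n^k$ satisfy $w\equiv(c,cA_n)$ and $c\not\equiv0$ modulo $\Phi_n$. Then $\wt w>\delta n$.
\end{corollary}

\begin{proof}
The annihilator of $x^{n/r}-1$ in $R_n$ is generated by $\Phi_n$. Hence $(x^{n/r}-1)w$ is a nonzero word of the code in Theorem~\ref{admissible}. Its weight is at most $2\wt w$.
\end{proof}

\begin{theorem}\label{systematic}
For every $n=r^a$ one can compute in time $n^{O(1)}$ a $k\times2$ matrix $A$ over $R_n$ such that
$$
\wt(c,cA)>\delta n\qquad\text{for all nonzero }c\in R_n^k .
$$
Thus there are explicit asymptotically good systematic quasi-cyclic codes of index $k+2$ and rate $k/(k+2)$.
\end{theorem}

\begin{proof}
The factors of $x^n-1=(x-1)\Phi_r\cdots\Phi_{r^a}$ are pairwise coprime. Define $A$ by
$$
A\equiv0\pmod{x-1},\qquad A\equiv A_{r^j}\pmod{\Phi_{r^j}}\quad(1\leqslant j\leqslant a).
$$
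Given $c\neq0$, let $n'$ be the largest divisor of $n$ with $c\not\equiv0\pmod{\Phi_{n'}}$. The word $(c,cA)$ is divisible by $(x^n-1)/(x^{n'}-1)$. In other words, it is the $(n/n')$-fold repetition of a nonzero word $w\in R_{n'}^{k+2}$. If $n'=1$, its weight is at least $n$.

If $n'>1$, the reduction of $(c,cA)$ modulo $x^{n'}-1$ satisfies the hypotheses of Corollary~\ref{lift} for $n'$. This reduction equals $(n/n')w$, and $n/n'\neq0$ in $\F_q$. So $\wt w>\delta n'$, and the repetition has weight greater than $\delta n$.
\end{proof}

For $q=2$, $r=3$, $k=1$ we have $e=2m/3$ and $H_2(0.035)<2/9$. We may then take $\gamma=0.035$, which gives $\delta>1/40$.

\begin{corollary}\label{orbits}
For $n=3^a$ one can compute in time $n^{O(1)}$ three vectors whose $3n$ cyclic shifts define a Cayley graph of $\F_2^n$ with second largest normalized eigenvalue at most $59/60$.
\end{corollary}

\begin{proof}
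Write $A=(g_1,g_2)$ and take the vectors $1,\bar g_1,\bar g_2$. The inner product of $c$ with $x^j\bar g$ is the coefficient of $x^j$ in $gc$. Hence the character indexed by $c$ has eigenvalue $1-2\wt(c,cA)/(3n)$.
\end{proof}

\begin{corollary}\label{woz}
Let $n=3^a>1$, and identify the field $F=\F_2[x]/(x^{2n/3}+x^{n/3}+1)$ with $\F_2^{2n/3}$ by its monomial basis. One can compute in time $n^{O(1)}$ elements $\alpha_1,\alpha_2\in F$ such that the Wozencraft code $\{(z,\alpha_1z,\alpha_2z)\mid z\in F\}$ has distance greater than $n/40$.
\end{corollary}

\begin{proof}
Reduce $A_n$ modulo $\Phi_n=x^{2n/3}+x^{n/3}+1$, and apply Corollary~\ref{lift} to the representatives of degree less than $2n/3$.
\end{proof}

A larger constant index gives an almost optimal relative distance.

\begin{theorem}\label{bias}
Let $0<\varepsilon<1$ and $r\geqslant2/\varepsilon$. There is a constant $\ell$ such that for every $n=r^a$ one can compute in time $n^{O(1)}$ elements $g_1,\dots,g_\ell\in R_n$ with
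$$
(1-\varepsilon)\Big(1-\frac1q\Big)\ \leqslant\ \frac{\wt(g_1c,\dots,g_\ell c)}{\ell n}\ \leqslant\ 1-\frac1q\qquad\text{for all nonzero }c\in R_n .
$$
In particular, for $q=2$ the cyclic shifts of $\bar g_1,\dots,\bar g_\ell$ form an $\varepsilon$-biased multiset in $\F_2^n$.
\end{theorem}

\begin{proof}
Put $\eta:=\varepsilon/(2r)$, $k:=1$, $h:=\lceil2/\eta\rceil$, and let $M$ be as in Lemma~\ref{inner2}. It suffices to find $G\in R_n^M$ such that $cG$ has at most $\varepsilon n$ common zeros for all $c\neq0$. Indeed, let the $g_i$ be the $\ell=q^M$ linear combinations of the entries of $G$. At each position that is not a common zero, exactly $(1-1/q)\ell$ of the $g_ic$ are nonzero.

Let $n'>1$ divide $n$, and write $n'=mt$ as above. With the matrices of Lemmas~\ref{inner2} and~\ref{blocks} put $G_{n'}:=(1,A_0)\Gamma$. For nonzero $c\in I_{n'}$ the word $(c,cA_0)$ has at most $t/h$ zero blocks. Hence the number of common zeros of $cG_{n'}$ is at most
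$$
mt/h+t\cdot\eta m/2\leqslant\eta n' .
$$

Next, let $w\in R_{n'}^M$ satisfy $w\equiv cG_{n'}$ and $c\not\equiv0$ modulo $\Phi_{n'}$. Denote by $Y$ its set of common zeros. For $1\leqslant s<r$ the element $x^{sn'/r}-1$ generates $I_{n'}$, so the preceding bound applies to $(x^{sn'/r}-1)w$. From each residue class modulo $n'/r$ that meets $Y$ remove one element of $Y$. Every remaining element is a common zero of one of these $r-1$ words. Therefore
$$
|Y|\leqslant n'/r+(r-1)\eta n'\leqslant\varepsilon n' .
$$

Finally, define $G$ by $G\equiv(1,\dots,1)\pmod{x-1}$ and $G\equiv G_{n'}\pmod{\Phi_{n'}}$ for all such $n'$. As in the proof of Theorem~\ref{systematic}, a word $cG$ with $c\neq0$ is the repetition either of a word $w$ of the above kind or of a nonzero word of $R_1^M$. In both cases at most $\varepsilon n$ positions are common zeros.
\end{proof}

\subsection{Codes from non-split tori}

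The elliptic outer code uses one of the $\ell$ entries for its own redundancy. This entry can be saved if the circulant size is the order of the norm-one torus of $\F_{q^e}/\F_{q^{e/2}}$.

\begin{theorem}\label{torus}
For every $\ell\geqslant2$ and $\rho<1-1/\ell$ there is an explicit infinite family of quasi-cyclic $\F_q$-codes of index $\ell$, rate at least $\rho$ and relative distance bounded away from zero. For $\ell=2$ they are left ideals of dihedral group algebras.
\end{theorem}

\begin{proof}
For $i\geqslant1$ the number $q^{2^i}+1$ has an odd prime factor, and $q$ has order $2^{i+1}$ modulo any such factor. Thus there are arbitrarily large odd primes $r$ modulo which $q$ has even order. Choose one of them and $0<\varepsilon<1$ so that
$$
(1-1/\ell)(1-1/r)(1-\varepsilon)\geqslant\rho .
$$
Let $m>1$ be a power of $r$. Then $e$ is even, and $q^{e/2}\equiv-1\pmod m$ because $(\Z/m)^*$ is cyclic. Put
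$$
n:=q^{e/2}+1,\qquad t:=n/m,\qquad d:=\lceil\varepsilon t\rceil .
$$
By \eqref{order} we have $m=O(\log n)$, and $n\to\infty$ as $m\to\infty$.

Let $U_\nu\subset K_\nu^*$ be the norm-one subgroup. It is cyclic of order $n=mt$. Since $\lambda_\nu$ has order $m$, the roots of $x^t-\lambda_\nu$ lie in $U_\nu$. They have the form $\omega\zeta^j$, where $\zeta$ has order $t$. Let $J_\nu\subset K_\nu[x]/(x^t-\lambda_\nu)$ be the ideal of polynomials vanishing at $\omega\zeta^j$ for $0\leqslant j\leqslant d-2$. It has dimension $t-d+1>(1-\varepsilon)t$ and, by the Vandermonde determinant, distance at least $d$. Through \eqref{decomp} the $J_\nu$ define an ideal $J\subset I_n$, each nonzero element of which has at least $d$ nonzero blocks.

Fix $0<\gamma\leqslant1-1/q$ such that $\ell H_q(\gamma)\leqslant e/(2m)$ for all $m$. Lemma~\ref{inner} applies to the sets $U_\nu$. With its elements $\beta_i$ define
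$$
C:=\Big\{\Big(c_1,\dots,c_{\ell-1},\ \sum_i\beta_ic_i\Big)\ \Big|\ c_i\in J\Big\}\subset R_n^\ell .
$$
This submodule is computed in time $n^{O(1)}$. Its dimension is $(\ell-1)(1-1/r)m(t-d+1)\geqslant\rho\ell n$. Its nonzero words have weight greater than $d\gamma\ell m\geqslant\varepsilon\gamma\ell n$.

Now let $\ell=2$ and $\beta=\beta_1$. The dihedral group algebra is $R_n\oplus R_n\sigma$, where $\sigma^2=1$ and $\sigma x=x^{-1}\sigma$. Left multiplication by $\sigma$ sends $(c_1,c_2)$ to $(\bar c_2,\bar c_1)$. As $q^{e/2}\equiv-1\pmod n$, we have $\bar c=c^{q^{e/2}}$ for all $c\in R_n$. Hence $\bar J=J$, and $\beta\bar\beta=\beta^n$ is the identity of $I_n$. Therefore $\sigma$ sends $(c,\beta c)$ to $(c',\beta c')$ with $c'=\bar\beta\bar c\in J$, and $C$ is a left ideal.
\end{proof}

Reading the two coefficients in each position as one element of $\F_{q^2}$ divides weights by at most $2$. This gives an explicit counterpart of \cite{SWS}.

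\begin{corollary}
There are explicit asymptotically good $\F_q$-linear cyclic codes over the alphabet $\F_{q^2}$, with rate at least any given $\rho<1/2$.
\end{corollary}

Table~\ref{binary} lists the binary codes obtained for $r=3$. Its first three rows use $k=1$ and $\gamma=0.035$. The last one uses $\varepsilon=1/2$ and $\gamma=0.024$, for which $H_2(\gamma)<1/6$. The constants have not been optimized.

\begin{table}[h]
\centering
{\small
\begin{tabular}{l|c|c|c|c|l}
code & $n$ & length & dimension & distance & reference\\ \hline\hline
index $3$ & admissible & $3n$ & $2n/3$ & $>n/20$ & Theorem~\ref{admissible}\\ \hline
triple circulant & $3^a$ & $3n$ & $n$ & $>n/40$ & Theorem~\ref{systematic}\\ \hline
Wozencraft & $3^a$ & $2n$ & $2n/3$ & $>n/40$ & Corollary~\ref{woz}\\ \hline
dihedral & $2^{3^a}+1$ & $2n$ & $>n/3$ & $>n/42$ & Theorem~\ref{torus}
\end{tabular}}
\caption{Explicit good binary codes ($a\geqslant1$)}\label{binary}
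\end{table}

\begin{remark}
Theorem~\ref{torus} cannot be extended to any $\rho>1-1/\ell$ without proving that cyclic codes are asymptotically good. Indeed, the words whose last $\ell-1$ entries vanish would form a cyclic code of rate at least $\ell\rho-\ell+1>0$ and of linear distance.
\end{remark}

\begin{remark}\label{open}
We do not reach the boundary rate $1-1/\ell$ itself. In particular, we do not construct good double circulant codes, which would replace three vectors by two in Corollary~\ref{orbits}. The method also needs a divisor of $n$ of logarithmic size, so it says nothing about prime circulant sizes.
\end{remark}

\end{document}
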